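\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{ex}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Mel}{Mel}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pardeg}{pardeg}
\numberwithin{equation}{section}

\begin{document}
\title{Laurent Polynomials, Mellin Transforms and\\ the Global Torelli Problem}
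\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a global Torelli theorem for hypersurfaces in tori of any dimension $d\geq 2$. After one monomial substitution, which depends only on the Newton polytope, every non-degenerate Laurent polynomial whose exponents affinely generate $\Z^d$ is determined, up to scaling and inversion of the variables, by the polarized integral Hodge structure of its zero set. We prove the corresponding statement in arbitrary codimension. As an application, the period map of a suitable finite sum of GKZ-systems is injective on the whole moduli space. The main tool is a theorem of the fixed part for Mellin transforms of Hodge modules.
\end{abstract}

\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification.} 14C34, 14D07, 32S35, 33C70.\\
Keywords: Torelli theorem, GKZ-system, Hodge module, Mellin transform}

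\section*{Introduction}
The periods of a family of hypersurfaces in a torus $T=(\C^*)^d$ satisfy the hypergeometric equations of Gelfand, Kapranov and Zelevinsky \cite{GKZ}, and Batyrev \cite{Bat} described the variation of mixed Hodge structures behind them. Reichelt \cite{Rei} extended this variation to a mixed Hodge module on the GKZ-system. In his construction, rational parameters appear when the Laurent polynomial is pulled back by an isogeny of $T$, and the Hodge module then lives on a finite direct sum of GKZ-systems. The Hodge and weight filtrations have since been computed in many cases \cite{RS,RW}. In this paper we ask whether these Hodge structures determine the Laurent polynomial.

This is a case of the global Torelli problem. Its classical positive answers concern curves, K3 surfaces \cite{PS}, cubics of dimension three and four \cite{CG,Voi1} and hyperk\"ahler manifolds \cite{Ver}, all of which have Hermitian symmetric period domains. For hypersurfaces of high dimension and degree one has generic Torelli theorems \cite{Don,Voi2}. These use the derivative of the period map, and so cannot exclude that two special points have the same periods. For toric hypersurfaces there are infinitesimal results \cite{Gie} and generic results for particular families \cite{CD}. Sheng and Xu \cite{SX} proved a global theorem for one family of cyclic covers of $\PP^3$.

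We show that the global theorem holds once one passes to a suitable finite cover. Consider smooth connected subvarieties $X\subset T$ of dimension $n\geq1$, of bounded degree and with non-zero Euler characteristic. For an isogeny $p$ onto $T$, let $H(p^{-1}X)$ be the polarized integral Hodge structure given by the image of $H^n_c$ in $H^n$. We prove that there is a single isogeny $p$ with cyclic kernel, depending only on the degree bound, such that
\[
H(p^{-1}X)\simeq H(p^{-1}X')\quad\Longleftrightarrow\quad X'=t\cdot X^{\pm1}\ \text{ for some } t\in T .
\]
This holds for all $X,X'$ which have trivial stabilizer and whose fundamental groups map onto $\pi_1(T)$ (Theorem \ref{thm:torelli}). No genericity is assumed, and the isomorphism is not required to respect any further structure. For isomorphisms that commute with the covering group, the last two hypotheses are unnecessary and one may take $p(x)=x^m$ (Theorem \ref{thm:equiv}). This gives the injectivity of the period map of Reichelt's Hodge modules, and a Torelli theorem for Kummer covers of arbitrary smooth projective varieties.

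Some cover is needed, since $H(X)=0$ when $X$ is the complement of a hyperplane arrangement. The method has two limitations. It gives no explicit bound for the degree of $p$, and it compares $p^{-1}X$ only with other varieties of the form $p^{-1}X'$.

The proof starts from the following observation. On a fixed set of compact cycles, an equivariant Hodge isometry is given by a matrix over the integral group ring of the covering group. Positivity of the Hodge metric bounds the sum of the squares of its coefficients independently of the cover. The coefficients are integers, so along a tower of covers the matrices have a limit which is a matrix of Laurent polynomials. This limit is a Hodge class in a Mellin transform, and we show that such classes come from skyscraper sheaves. The theorem of Cattani, Deligne and Kaplan \cite{CDK} then allows us to replace the tower by one of its members.

The Mellin transform and its generic vanishing theorem are due to Loeser, Sabbah and Gabber \cite{LoS,GL}. Twisting by many characters to strengthen a period map is an idea of Lawrence and Sawin \cite{LaS}, who used it to obtain large monodromy; for tori see \cite{Ji}. Over finite fields, Booher and Voloch \cite{BV} recover curves from the $L$-functions of abelian covers. Our use of Sylow subgroups follows Babai's treatment of Cayley graphs \cite{Bab}, and one step is a variant of Higman's theorem on torsion units in group rings \cite{Hig}.

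The paper is organized as follows. The first section proves the theorem of the fixed part (Theorem \ref{thm:fixed}). The second section studies the Hodge structures of abelian covers and carries out the passage to the limit. The third section contains the two Torelli theorems and the applications to GKZ-systems and to projective varieties (Corollaries \ref{cor:GKZ} and \ref{cor:proj}).

\section{Mellin Transforms of Hodge Modules}

In this section we show that an element of the Mellin transform of a pure Hodge module cannot have the same Hodge type at all general characters, unless it comes from a summand with finite support. We use the formalism of mixed Hodge modules and its weight estimates \cite{Sai}.

Let $e:\widetilde T=\C^d\to T$, $z\mapsto (e^{2\pi i z_k})_k$, be the universal cover, with covering group $G=\Z^d$. Put $\Char(T)=\Hom(G,\C^*)$. A statement holds for \emph{general} $\chi$ if it holds outside a proper Zariski closed subset of $\Char(T)$. If only torsion characters are concerned, this subset may be taken to be Galois stable.

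Let $L_\chi$ be the local system on $T$ of locally constant functions $u$ on $\widetilde T$ with $g^*u=\chi(g)u$. It is a quotient of $e_!\C$ by the map $u\mapsto\sum_g\chi(g)^{-1}g^*u$. For a constructible complex $K$ on $T$, the complex $R\Gamma_c(\widetilde T,e^{-1}K)=R\Gamma_c(T,K\otimes e_!\C)$ has finitely generated cohomology over $\C[G]$. Its derived fibre at $\chi$ is $R\Gamma_c(T,K\otimes L_\chi)$.

\begin{defn}
Let $\C(G)$ be the fraction field of $\C[G]$. We put
\[
\Mel(K):=H^0_c(\widetilde T,e^{-1}K)\otimes_{\C[G]}\C(G).
\]
\end{defn}

An element $\xi\in\Mel(K)$ has a value $\xi_\chi\in H^0_c(T,K\otimes L_\chi)$ at general $\chi$, functorially in $K$. By generic base change, $\xi\neq0$ implies $\xi_\chi\neq0$ for general $\chi$.

\begin{thm}[\cite{GL}, {\cite[Theorem 2.1]{Kra}}]\label{thm:GV}
Let $K$ be a perverse sheaf on $T$. For general $\chi$, the maps $H^i_c(T,K\otimes L_\chi)\to H^i(T,K\otimes L_\chi)$ are isomorphisms, and both sides vanish for $i\neq0$.
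\end{thm}

For torsion $\chi$, let $\LL_\chi$ be the rational local system whose complexification is the sum of the Galois conjugates of $L_\chi$. We give it Hodge type $(0,0)$. If $K\in D^bMHM(T)$, then $H^0_c(T,K\otimes L_\chi)$ is a direct summand of the complexified mixed Hodge structure $H^0_c(T,K\otimes\LL_\chi)_\C$.

\begin{defn}
We call $K\in D^bMHM(T)$ generically pure of weight $w$ if $H^0_c(T,K\otimes L_\chi)$ is pure of weight $w$ for general torsion $\chi$. In this case $\xi\in\Mel(K)$ has constant type if there is an integer $p$ such that $\xi_\chi$ has type $(p,w-p)$ for general torsion $\chi$.
\end{defn}

\begin{lem}\label{lem:pure}
A pure Hodge module of weight $w$ is generically pure of weight $w$. If $K$ is generically pure of weight $w$, there is an isomorphism $\Mel(K)\simeq\Mel(\Gr^W_w\cH^0K)$ which preserves the elements of constant type.
\end{lem}
\begin{proof}
For a pure Hodge module, $H^0_c$ has weights $\leq w$ and $H^0$ has weights $\geq w$, so the first claim follows from Theorem \ref{thm:GV}. Apply this and Theorem \ref{thm:GV} to all $\Gr^W_k\cH^iK$. It follows that the morphisms
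\[
K\longleftarrow\tau_{\leq0}K\longrightarrow\cH^0K\longleftarrow W_w\cH^0K\longrightarrow \Gr^W_w\cH^0K
\]
induce isomorphisms on $H^0_c(T,-\otimes L_\chi)$ for general torsion $\chi$, and hence on $\Mel$.
\end{proof}

\begin{ex}
Let $X=\{x_1+x_2=1\}\subset(\C^*)^2$ and $\chi=e^{2\pi i\langle\beta,\cdot\rangle}$ with rational $0<\beta_1,\beta_2<1$. Then $H^1_c(X,L_\chi)$ is a line of type $(1,0)$ if $\beta_1+\beta_2<1$, and a line of type $(0,1)$ if $\beta_1+\beta_2>1$. So no non-zero element of $\Mel(\Q_X^H[1])$ has constant type.
\end{ex}

\begin{thm}\label{thm:fixed}
Let $\cM$ be a polarizable pure Hodge module on $T$ without non-zero summands of finite support. Then every $\xi\in\Mel(\cM)$ of constant type is zero.
\end{thm}

We will reduce the theorem to the case $d=1$, where we need a supply of square integrable forms. Let $\Delta\subset\C^*$ be finite and $U=\C^*\setminus\Delta$. Let $\WW$ be a polarized complex variation of Hodge structures on $U$ with quasi-unipotent local monodromy. An algebraic section of its flat bundle has \emph{order $>c$} at a puncture if it lies in the Deligne lattice whose residue has eigenvalues in $(c,c+1]$.

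\begin{lem}\label{lem:section}
Assume that $\WW$ is irreducible and does not extend to a local system on $\C^*$. Let $E$ be the smallest non-zero term of its Hodge filtration. Then there are a non-zero algebraic section $u$ of $E$ and a non-empty open interval $I\subset\R$ such that, for all $\beta\in I$, the section $u$ has order $>-1$ along $\Delta$, order $>-\beta$ at $0$ and order $>\beta$ at $\infty$.
\end{lem}
\begin{proof}
These conditions define an extension $E_\beta$ of $E$ to $\PP^1$. Let $k$ be the rank of $E$, and let $a_{s,1},\dots,a_{s,k}\in\R/\Z$ be its parabolic weights at the puncture $s$. Write $a^{(c)}$ for the representative of $a$ in $(c,c+1]$. By the definition of the parabolic degree,
\[
\deg E_\beta=\pardeg E-\sum_{s\in\Delta}\sum_i a_{s,i}^{(-1)}-\sum_i a_{0,i}^{(-\beta)}-\sum_i a_{\infty,i}^{(\beta)} .
\]
For every $a$ we have $\int_0^1a^{(-\beta)}d\beta=0$ and $\int_0^1a^{(\beta)}d\beta=1$. Therefore
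\begin{equation}\label{eq:average}
\int_0^1(\deg E_\beta+k)\,d\beta=\pardeg E+\sum_{s\in\Delta}\sum_i|a_{s,i}^{(-1)}| .
\end{equation}
The parabolic Higgs bundle of the irreducible variation $\WW$ is stable of degree zero \cite{Sim}, and $E$ is a quotient Higgs bundle of it. So $\pardeg E>0$ unless $E$ is the whole bundle. In the latter case $\pardeg E=0$ and $\WW$ is unitary. Its local monodromy at some point of $\Delta$ is then non-trivial and semisimple, so the last sum in \eqref{eq:average} is positive.

Thus \eqref{eq:average} is positive in both cases. The bundle $E_\beta$ is locally constant in $\beta$ outside a discrete set. Hence it is constant on some open interval on which $h^0(E_\beta)\geq\deg E_\beta+k>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $w$ be the weight of $\cM$, and suppose that $\xi\neq0$ has constant type $(p,w-p)$. Multiplying by an element of $\C[G]$, we may assume that $\xi$ is given by a class in $H^0_c(\widetilde T,e^{-1}\cM)$.

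\medskip\noindent\emph{The case $d=1$.} The perverse sheaf of $\cM$ is $j_*\VV_\Q[1]$, where $j:U\to\C^*$ is the inclusion of some $U$ as above and $\VV_\Q$ is a variation of weight $w-1$. By \cite[1.13]{Del}, its complexification is a direct sum of irreducible polarized complex variations. The projectors have type $(0,0)$, so they preserve the Hodge decomposition of the cohomology. We may therefore assume that $\xi$ belongs to one irreducible summand $\VV$. This summand does not extend to a local system on $\C^*$, because then $\Mel(j_*\VV[1])$ would vanish.

Let $p_-\leq p_+$ be the smallest and the largest $i$ with $\VV^{i,w-1-i}\neq0$. We claim that $p\leq p_-$. The same claim for the conjugate class $\bar\xi$, which belongs to $\overline\VV$ and has constant type $(w-p,p)$, reads $w-p\leq w-1-p_+$. Together they give $p_++1\leq p\leq p_-$, which is the desired contradiction.

To prove the claim, assume $p>p_-$. Put $\widetilde U=e^{-1}U$. The map $H^1_c(\widetilde U,\VV)\to H^1_c(\widetilde T,j_*\VV)$ is surjective, so $\xi$ is represented by a compact $1$-cycle $\gamma$ on $\widetilde U$ with coefficients in $\VV$. For an algebraic section $v$ of the flat bundle of $\WW=\VV^\vee$, consider the entire function
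\[
\widehat v(\beta)=\int_\gamma x^\beta\, v\,\frac{dx}{x},\qquad x^\beta=e^{2\pi i\beta z}.
\]
Take $u$ and $I$ from Lemma \ref{lem:section}; here $E=F^{-p_-}$. Let $\beta\in I$ be rational and let $\chi(1)=e^{-2\pi i\beta}$. The form $x^\beta u\,dx/x$ has coefficients in $F^{-p_-}(\WW\otimes L_{\chi^{-1}})$, and in a local coordinate its coefficient has order $>-1$ at every puncture of $\PP^1$. It is therefore square integrable. By Zucker's theorem \cite{Zuc} it defines a class in $F^{1-p_-}$ of the intersection cohomology of $\PP^1$, and hence of $H^1(\C^*,j_*\WW\otimes L_{\chi^{-1}})$. For general $\chi$, its cup product with $\xi_\chi$ lies in $F^{p+1-p_-}H^2_c(\C^*)=0$. So $\widehat u$ vanishes on a dense subset of $I$, and thus identically.

Let $\mathsf N$ be the space of global sections of the minimal extension of $\WW$ to $\C^*$. It is a simple module over $\C[x^{\pm1}]\langle x\partial_x\rangle$, and it contains $u$ because $u$ has order $>-1$ along $\Delta$. We have
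\[
\widehat{xv}(\beta)=\widehat v(\beta+1),\qquad \widehat{x\partial_xv}(\beta)=-\beta\,\widehat v(\beta).
\]
So $\{v\in\mathsf N\mid\widehat v=0\}$ is a non-zero submodule, and hence equals $\mathsf N$. For each $\beta$, the forms $x^\beta v\,dx/x$ with $v\in\mathsf N$ span
\[
H^1(\C^*,j_*\WW\otimes L_{\chi^{-1}})\simeq\mathsf N/(x\partial_x+\beta)\mathsf N .
\]
By Verdier duality $\xi_\chi=0$ for all $\chi$, which contradicts $\xi\neq0$. This proves the claim.

\medskip\noindent\emph{The case $d>1$.} We may assume that $\cM$ has strict support on an irreducible variety of positive dimension. Write $T=\C^*\times T'$ so that the first coordinate $x$ is not constant on this variety. Then $\cM$ has no quotient supported in a fibre of $x$, so $\cM|_{\{t\}\times T'}[-1]$ is perverse for every $t\in\C^*$. By Theorem \ref{thm:GV}, the stalk of $Rx_!(\cM\otimes L_{\chi'})$ at $t$ is concentrated in degree $-1$ for general $\chi'\in\Char(T')$. This holds for all $t$ simultaneously. Indeed, if $e'$ is the universal cover of $T'$, then $Rx_!(\cM\otimes e'_!\C)$ is a constructible complex of $\C[\pi_1(T')]$-modules, so its stalks fall into finitely many isomorphism classes.

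Choose a torsion character $\chi'$ all of whose conjugates are general, and put $\cM'=x_!(\cM\otimes\LL_{\chi'})$. Its underlying complex is a sheaf placed in degree $-1$. It has no negative perverse cohomology because $x$ is affine. So $\cM'$ is a mixed Hodge module, and it has no quotient with finite support since its stalks vanish in degree $0$. Its weights are $\leq w$. Hence $\Gr^W_w\cM'$ is a quotient of $\cM'$ and has no summand with finite support.

The line $\Char(\C^*)\times\{\chi'\}$ and its conjugates meet the exceptional sets for $\cM$ and $\xi$ in finitely many points. Therefore $\cM'$ is generically pure of weight $w$, and the image $\xi'\in\Mel(\cM')$ of $\xi$, whose values are $\xi'_{\chi_1}=\xi_{(\chi_1,\chi')}$, is non-zero and of constant type. By Lemma \ref{lem:pure} this contradicts the case $d=1$.
\end{proof}

\begin{cor}\label{cor:fibres}
Let $\delta:Y\to T$ be a morphism of varieties and $\LL$ a rational local system on $Y$ with finite monodromy. Assume that $K=\delta_!\LL[k]$ is generically pure of weight $k$. Then the elements of constant type span a $\C(G)$-subspace of $\Mel(K)$ of dimension at most
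\[
\sum_{t\in T}\dim H^k_c(\delta^{-1}(t),\LL).
\]
\end{cor}
\begin{proof}
Let $\bigoplus_t (i_t)_*V_t$ be the part of $\Gr^W_k\cH^0K$ with finite support. By Lemma \ref{lem:pure} and Theorem \ref{thm:fixed}, the dimension in question is at most $\sum_t\dim V_t$. Since $K$ has weights $\leq k$, the module $(i_t)_*V_t$ is a quotient of $\cH^0K$. Hence $V_t$ is a quotient of weight $k$ of the term $E_2^{0,0}$ in
\[
E_2^{a,b}=H^a(i_t^*\cH^bK)\ \Longrightarrow\ H^{k+a+b}_c(\delta^{-1}(t),\LL).
\]
The term $E_2^{a,b}$ vanishes for $a>0$ and has weights $\leq k+a+b$. So no differential leaves $E^{0,0}$, and those which arrive have images of weight $<k$. Thus $V_t$ is a quotient of $E_\infty^{0,0}$.
\end{proof}

\section{Abelian Covers and their Hodge Structures}

In this section we take a sequence of bounded morphisms between the Hodge structures of larger and larger covers, and pass to a limit to which Corollary \ref{cor:fibres} applies.

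From now on, $X$ and $X'$ denote smooth connected closed subvarieties of $T$ of dimension $n\geq1$ with non-zero Euler characteristic. Put $\widetilde X=e^{-1}X$ and $\Lambda=\Z[G]$. A surjection $\varphi:G\to\Gamma$ onto a finite group defines an isogeny $\widetilde T/\ker\varphi\to T$ and an \'etale $\Gamma$-cover $X_\varphi=\widetilde X/\ker\varphi$ of $X$. We set
\[
H(X_\varphi):=\operatorname{im}\big(H^n_c(X_\varphi,\Z)\longrightarrow H^n(X_\varphi,\Q)\big).
\]
The cup product induces a non-degenerate integral form $Q$ on this lattice. A \emph{Hodge isometry} is an isomorphism of Hodge structures which preserves $Q$.

Embed $X$ as a closed subvariety of an affine space, and let $\omega$ be the restriction of the Fubini--Study form.

\begin{lem}\label{lem:norm}
Up to the usual sign, $Q$ polarizes $H(X_\varphi)$, and $H(X_\varphi)_\Q=W_nH^n(X_\varphi,\Q)$. If $\eta$ is a closed $n$-form with compact support on $X_\varphi$, then the Hodge norm of its class is at most the $L^2$-norm of $\eta$ for the pull-back of $\omega$.
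\end{lem}
\begin{proof}
Normalize the projective closure of $X$ in $X_\varphi$, and resolve the singularities by blowing up at infinity. The resulting compactification $Y$ has an ample divisor supported on the boundary. Let $\omega'$ be a K\"ahler form in its class. The classes of the K\"ahler forms $\omega_\epsilon=\omega+\epsilon\omega'$ are combinations of boundary divisors. So the image $I$ of $H^n_c(X_\varphi,\Q)$ in $H^n(Y,\Q)$ is primitive for each of them, and $Q$ polarizes $I$. In particular $H^n(Y,\Q)=I\oplus I^\perp$. By duality $I^\perp$ is the kernel of the restriction to $X_\varphi$, which gives the first two claims.

On primitive classes the Hodge norm is the $L^2$-norm of the harmonic representative. Hence the Hodge norm of $[\eta]$ is at most the $L^2$-norm of $\eta$ for $\omega_\epsilon$. Now let $\epsilon\to0$.
\end{proof}

The $\Lambda$-module $M(X)=H^n_c(\widetilde X,\Z)\simeq H_n(\widetilde X,\Z)$ is finitely generated. A class $\gamma\in M(X)$ has a push-forward $\gamma_\varphi\in H(X_\varphi)$ and values $\gamma_\chi\in H_\chi(X):=H^n_c(X,L_\chi)$. If a form $\eta$ with compact support represents $\gamma$, then $\sum_g\chi(g)^{-1}g^*\eta$ represents $\gamma_\chi$. If $\chi$ factors through $\varphi$, we can regard $\gamma_\chi$ as a class on $X_\varphi$, and Lemma \ref{lem:norm} gives
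\begin{equation}\label{eq:bound}
\|\gamma_\chi\|^2\ \leq\ |\Gamma|\int_X\Big(\sum_{g\in G}|g^*\eta|\Big)^2\frac{\omega^n}{n!}\ =\ |\Gamma|\cdot C_\gamma .
\end{equation}
The constant $C_\gamma$ depends neither on $\varphi$ nor on $\chi$.

We write $\langle u,v\rangle=\int_Xu\wedge v$ for the pairing of $H_\chi(X)$ with $H_{\chi^{-1}}(X)$. On $X_\varphi$ it equals $|\Gamma|^{-1}Q(u,v)$.

\begin{lem}\label{lem:good}
There are $\gamma^1,\dots,\gamma^r\in M(X)$, with $r\geq1$, and $0\neq h\in\Lambda$ such that the following holds on the set $\{h\neq0\}\subset\Char(T)$.
\begin{enumerate}
\item The maps $H^i_c(X,L_\chi)\to H^i(X,L_\chi)$ are isomorphisms, these spaces vanish for $i\neq n$, and $\gamma^1_\chi,\dots,\gamma^r_\chi$ is a basis of $H_\chi(X)$.
\item The Hodge filtrations at the torsion characters extend to a filtration $F^\bullet H_\chi(X)$ which, in this basis, depends continuously on the unitary character $\chi$.
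\end{enumerate}
\end{lem}
\begin{proof}
Let $\overline X$ be a smooth projective compactification whose boundary $D=\bigcup D_i$ has simple normal crossings. The vectors $v_i=(\operatorname{ord}_{D_i}x_k)_k\in G$ are non-zero because $X$ is closed in $T$. We take $h$ divisible by all $v_i-1$. Then $L_\chi$ has non-trivial monodromy around every $D_i$, so $H^i_c=H^i$. As $X$ is affine, this cohomology is concentrated in degree $n$, and its dimension $r$ is the absolute value of the Euler characteristic. Choose the $\gamma^\mu$ to be a basis of $M(X)$ over the fraction field of $\Lambda$. The first claim then holds by generic base change, after replacing $h$ by a multiple.

Let $\chi=e^{2\pi i\langle\beta,\cdot\rangle}$, where $\beta$ varies in a connected component of the subset of $\R^d$ on which no $\langle\beta,v_i\rangle$ is an integer. The canonical extension of $L_\chi$ is the fixed line bundle $E=\cO(\sum\lfloor\langle\beta,v_i\rangle\rfloor D_i)$ with the connection $d+\sum\beta_k\,dx_k/x_k$. The complex $\Omega^\bullet_{\overline X}(\log D)\otimes E$ computes $H^*(X,L_\chi)$, and we let $F^\bullet$ be induced by its stupid filtration. For rational $\beta$ this is the Hodge filtration, and the spectral sequence degenerates at $E_1$ \cite[\S3]{EV}. Hence $H^q(\Omega^p_{\overline X}(\log D)\otimes E)=0$ for $p+q\neq n$.

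The spectral sequence therefore also degenerates when the $\beta_k$ are treated as indeterminates, and its terms are free over $\C[\beta]$. So $H_\chi(X)$ has a basis adapted to $F^\bullet$ which consists of forms $x^\beta\vartheta(\beta)$, where $\vartheta(\beta)$ is an algebraic $n$-form on $X$ depending polynomially on $\beta$. The integrals of these forms over compact cycles of $\widetilde X$ are continuous in $\beta$. This proves the second claim.
\end{proof}

Any non-zero multiple of $h$ has the same properties. We fix one $h$ which works for both $X$ and $X'$ and whose zero set is stable under inversion, and call $\chi$ \emph{good} if $h(\chi)\neq0$. The Gram matrix $\Sigma(\chi)=(\langle\gamma^\mu_\chi,\gamma^\nu_{\chi^{-1}}\rangle)$ has entries in $\Lambda$ and is invertible at good characters. Primes denote the corresponding objects for $X'$.

We will have to compare characters on $X$ with different characters on $X'$. Let $N\subset G\times G$ be a subgroup which meets both factors trivially, and put $P=(G\times G)/N$. We write the characters of $P$ as pairs $(\chi,\chi')$, acting by $(g,g')\mapsto\chi(g)\chi'(g')^{-1}$. The main example is the diagonal $N$, for which $P\simeq G$ and $\chi=\chi'$.

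\begin{defn}
An $r\times r'$ matrix $b$ over $\Z[P]$ is a Hodge matrix if the following holds for every unitary character $(\chi,\chi')$ of $P$ with $\chi,\chi'$ good. The bilinear form on $H_\chi(X)\times H_{\chi'^{-1}}(X')$ with matrix $b(\chi,\chi')$ in the chosen bases vanishes on $F^p\times F^{n+1-p}$ for all $p$.
\end{defn}

Let $T_N\subset T\times T$ be the subtorus spanned by $N$. Put $T''=(T\times T)/T_N$, and let $\delta:X\times X'\to T''$ be the projection. For diagonal $N$ this is $\delta(x,x')=x^{-1}x'$. Each connected component $C$ of $\Hom(P,\C^*)$ is given by
\[
\chi^{-1}\boxtimes\chi'=\rho\cdot\psi,\qquad\psi\in\Char(T''),
\]
for a torsion character $\rho$ of $G\times G$. For the identity component we take $\rho=1$.

\begin{prop}\label{prop:matrix}
The restrictions to $C$ of all Hodge matrices span a vector space over the function field of $C$ of dimension at most
\[
\sum_{t\in T''}\dim H^{2n}_c(\delta^{-1}(t),\LL_\rho).
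\]
\end{prop}
\begin{proof}
Since $N$ meets both factors trivially, both projections $C\to\Char(T)$ are surjective. So $\chi$ and $\chi'$ are good for general $\psi$, and then
\[
H^{2n}_c(X\times X',L_\rho\otimes\delta^{-1}L_\psi)=H_{\chi^{-1}}(X)\otimes H_{\chi'}(X').
\]
The same applies to the conjugates of $\rho$. Hence $K=\delta_!\LL_\rho[2n]$ is generically pure of weight $2n$.

The classes $\gamma^\mu\times\gamma'^\nu$ on $\widetilde X\times\widetilde X'$ push forward to elements of $\Mel(K)$ with values $\gamma^\mu_{\chi^{-1}}\otimes\gamma'^\nu_{\chi'}$. For a Hodge matrix $b$, let $\xi_b$ be their linear combination with coefficient matrix $\Sigma^{-1}b\,\Sigma'^{-1}$, whose entries are rational functions on $C$. Under Poincar\'e duality, the value of $\xi_b$ is the bilinear form with matrix $b(\chi,\chi')$. By the definition of a Hodge matrix, this value lies in $F^n$.

The classes $\gamma^\mu,\gamma'^\nu$ and the coefficients of $b$ are real. So the condition at $(\chi^{-1},\chi'^{-1})$ shows that the value also lies in $\overline F{}^n$. Thus $\xi_b$ has constant type $(n,n)$, and Corollary \ref{cor:fibres} gives the claim.
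\end{proof}

Now let $\varphi,\varphi':G\to\Gamma$ be two surjections, and let $\Phi:H(X_\varphi)_\Q\to H(X'_{\varphi'})_\Q$ be a $\Gamma$-equivariant linear map. We call $\Phi$ \emph{integral} if $Q(\Phi\gamma_\varphi,\gamma'_{\varphi'})\in\Z$ for all $\gamma\in M(X)$ and $\gamma'\in M(X')$. In this case we define a matrix over $\Z[\Gamma]$ by
\[
b(\Phi)_{\mu\nu}=\sum_{g\in\Gamma}Q(\Phi g^*\gamma^\mu_\varphi,\gamma'^\nu_{\varphi'})\,g^{-1}.
\]
For a character $\psi$ of $\Gamma$, put $\chi=\psi\varphi$ and $\chi'=\psi\varphi'$. Then
\begin{equation}\label{eq:entries}
b(\Phi)_{\mu\nu}(\psi)=\langle\Phi\gamma^\mu_\chi,\gamma'^\nu_{\chi'^{-1}}\rangle,\qquad |b(\Phi)_{\mu\nu}(\psi)|\leq C_0\|\Phi\| .
\end{equation}
Here $\|\Phi\|$ is the operator norm for the Hodge metrics, and by \eqref{eq:bound} the constant $C_0$ does not depend on the covers.

\begin{prop}\label{prop:limit}
Let $\varphi_j,\varphi'_j:G\to\Gamma_j$ be surjections onto finite groups such that each non-zero element of $G$ lies in only finitely many of their kernels. Let $\Phi_j:H(X_{\varphi_j})_\Q\to H(X'_{\varphi'_j})_\Q$ be integral equivariant morphisms of Hodge structures of bounded norm, with $b(\Phi_j)\neq0$. After passing to a subsequence, put
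\[
N=\{(g,g')\mid\varphi_j(g)=\varphi'_j(g')\text{ for almost all }j\}.
\]
Then there is a non-zero Hodge matrix $b$ over $\Z[P]$. Moreover, $b$ satisfies every homogeneous linear relation which holds for all $b(\Phi_j)$ and whose coefficients are continuous functions of the unitary characters of $P$.
\end{prop}
\begin{proof}
By a diagonal argument we may assume that $\varphi_j(g)\neq\varphi'_j(g')$ for almost all $j$ whenever $(g,g')\notin N$. The group $N$ meets both factors trivially and is finitely generated. So for large $j$ the map $(g,g')\mapsto\varphi_j(g)\varphi'_j(g')^{-1}$ defines a surjection $P\to\Gamma_j$, and any finite subset of $P$ eventually injects into $\Gamma_j$.

Multiply $b(\Phi_j)$ by an element of $\Gamma_j$ so as to obtain a matrix $b_j$ whose coefficient at the neutral element is non-zero. This preserves homogeneous linear relations. By \eqref{eq:entries} and Parseval's identity, the sum of the squares of all coefficients of $b_j$ is bounded. View these coefficients as a function on $P$ with values in integer matrices. A subsequence converges pointwise. The limit is non-zero, integer valued and square summable, so it has finite support. It therefore defines a matrix $b\neq0$ over $\Z[P]$.

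Let $\widehat P$ be the compact group of unitary characters, with Haar measure $\mu$. Let $\mu_j$ be the normalized counting measure on $\widehat\Gamma_j\subset\widehat P$. The measures $b_j\mu_j$ have bounded total variation, and their Fourier coefficients converge to those of $b\mu$. Hence they converge weakly to $b\mu$. This proves the last assertion.

Let $\Pi_p(\chi)$ be the standard orthogonal projector of $\C^r$ onto $F^pH_\chi(X)$. Since $\Phi_j$ is a morphism of Hodge structures, \eqref{eq:entries} gives
\[
h(\chi)h(\chi')\cdot{}^t\Pi_p(\chi)\;b_j(\chi,\chi')\;\Pi'_{n+1-p}(\chi'^{-1})=0\quad\text{on }\widehat\Gamma_j .
\]
By Lemma \ref{lem:good}, the coefficients of this relation, extended by zero, are continuous on $\widehat P$. So $b$ satisfies it as well, which means that $b$ is a Hodge matrix.
\end{proof}

\section{Torelli Theorems and GKZ-systems}

In this section we prove the main results and apply them to hypergeometric systems. Fix $d$, $n\geq1$ and a degree bound. Let $\mathcal F$ be the set of smooth connected closed subvarieties of $T$ of dimension $n$ and non-zero Euler characteristic whose closures in $\PP^d$ satisfy this bound.

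\begin{thm}\label{thm:equiv}
Let $\varphi_j:G\to\Gamma_j$ be finite quotients whose kernels decrease and have trivial intersection, for example $\Gamma_j=(\Z/j!)^d$. Then there is an index $j$ with the following property. If $\ker\varphi\subset\ker\varphi_j$ and $X,X'\in\mathcal F$, then an equivariant Hodge isometry $H(X_\varphi)\simeq H(X'_\varphi)$ exists if and only if $X'=tX$ for some $t\in T$.
\end{thm}

We call $X$ \emph{primitive} if $\pi_1(X)\to G$ is surjective and $tX=X$ holds only for $t=1$. For a prime $\ell$ and a transcendental number $\tau\in\Z_\ell$, define
\[
\alpha:G\longrightarrow\Z_\ell,\qquad\alpha(g)=g_1+g_2\tau+\dots+g_d\tau^{d-1}.
\]
Let $X_j$ be the cyclic cover of $X$ of degree $\ell^j$ given by $\alpha\bmod\ell^j$.

\begin{thm}\label{thm:torelli}
For every sufficiently large prime $\ell$ and every $\tau$ as above, there is an index $k_0$ with the following property. If $k\geq k_0$ and $X,X'\in\mathcal F$ are primitive, then $H(X_k)$ and $H(X'_k)$ are isomorphic as polarized integral Hodge structures if and only if $X'=tX$ or $X'=tX^{-1}$ for some $t\in T$.
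\end{thm}

In both theorems the ``if'' part holds because translations and inversion lift along isogenies. We now prepare the proof of the converse.

By the theory of Chow varieties, resolution of singularities and noetherian induction, the members of $\mathcal F$ are among the fibres of finitely many smooth families $\mathcal X\subset T\times S$. Here each base $S$ is smooth and connected, and each family has a relative normal crossing compactification. These families and their covers are topologically locally trivial. We transport the classes $\gamma^\mu$ along paths in $S$, so that one $h$ satisfies Lemma \ref{lem:good} for all fibres. For each $\varphi$, the local system of the $H^n_c(X_\varphi,\Q)$ underlies a smooth mixed Hodge module. So by Lemma \ref{lem:norm} the lattices $H(X_\varphi)$ form a polarized variation of Hodge structures on $S$.

Put $H^\flat(X_\varphi)=h\cdot H(X_\varphi)_\Q$. This is a rational Hodge substructure, and its complexification is the sum of the eigenspaces $H_\chi(X)$ of the good characters of $\Gamma$. We extend maps defined on $H^\flat$ by zero on its orthogonal complement. Let
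\[
J_{\min}\subset J_{\max}\subset H^\flat(X_\varphi)
\]
be the orthogonal projections of $\{\gamma_\varphi\mid\gamma\in M(X)\}$ and of $H(X_\varphi)$. By Lemma \ref{lem:good}, both are lattices of full rank.

\begin{lem}\label{lem:closed}
Let $S,S'$ be two of the bases above, and fix a local system of lattices in $\Hom(H^\flat(X_\varphi),H^\flat(X'_\varphi))$ on $S\times S'$. Let $\mathcal I$ be a set of isometries in its fibres which is stable under parallel transport. Then the points of $S\times S'$ at which some member of $\mathcal I$ is a Hodge isometry form a Zariski closed subset.
\end{lem}
\begin{proof}
By \cite[Theorem 1.1]{CDK}, the integral Hodge classes of bounded self-intersection in a polarized variation of weight zero form an algebraic variety which is finite over the base. An isometry has self-intersection $\dim H^\flat$, and the Hodge isometries in $\mathcal I$ form a union of connected components of this variety.
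\end{proof}

Suppose that $\ker\varphi\subset\ker\varphi_0$, and let $f:X_\varphi\to X_{\varphi_0}$ be the projection. Then $f_*$ is a morphism of integral Hodge structures with $f_*\gamma_\varphi=\gamma_{\varphi_0}$. It kills the eigenspaces of the characters which do not factor through $\varphi_0$. On the sum of the other eigenspaces it is an isomorphism which multiplies $Q$ by $\deg f$. A Hodge isometry $\Phi$ which respects these two summands therefore \emph{descends} to a rational Hodge isometry $\Phi_0$ with $\Phi_0f_*=f_*\Phi$.

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
It suffices to treat one pair $S,S'$. Let $R_j\subset S\times S'$ be the set of pairs $(X,X')$ for which there is an equivariant Hodge isometry $\Phi:H^\flat(X_{\varphi_j})\to H^\flat(X'_{\varphi_j})$ such that $h\Phi$ is integral. The condition $Q(h\Phi J_{\min},J'_{\min})\subset\Z$ defines a lattice, so $R_j$ is closed by Lemma \ref{lem:closed}. Equivariant isometries descend, and descent preserves integrality because
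\[
Q(h\Phi_0\gamma_{\varphi_0},\gamma'_{\varphi_0})=\sum_{g\in\ker\varphi_0/\ker\varphi}Q(h\Phi\gamma_\varphi,g^*\gamma'_\varphi).
\]
Hence the $R_j$ decrease. Since $S\times S'$ is noetherian, there is an index $j$ with $R_j=\bigcap_iR_i$.

Let $\ker\varphi\subset\ker\varphi_j$. An equivariant Hodge isometry $H(X_\varphi)\simeq H(X'_\varphi)$ restricts to $H^\flat$ and descends. So $(X,X')$ lies in $R_j$, and hence in every $R_i$. Let $\Phi_i$ be the corresponding isometries. The morphisms $h\Phi_i$ are integral and of bounded norm. For large $i$ the image of $h$ in $\Z[\Gamma_i]$ is non-zero, so $\Gamma_i$ has a good character and $b(h\Phi_i)\neq0$.

Proposition \ref{prop:limit} now gives a non-zero Hodge matrix for the diagonal $N$. By Proposition \ref{prop:matrix}, some fibre $\delta^{-1}(t)\simeq X\cap t^{-1}X'$ has $H^{2n}_c\neq0$. This fibre has dimension $n$, so $X'=tX$.
\end{proof}

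For Theorem \ref{thm:torelli} we have to recover the covering group from the Hodge structure. For each of the finitely many families choose a non-zero entry $\sigma$ of the Gram matrix $\Sigma$, and take $h$ divisible by these entries. The dimensions of all $H_\chi(X)$ are bounded by the number of cells in a finite model of $X$. Let $\ell$ be an odd prime such that $\ell-1$ exceeds these dimensions and $h\not\equiv0\bmod\ell$.

Put $g_0=(1,0,\dots,0)$. We write the group $\Gamma_j=\Z/\ell^j$ multiplicatively, with the image $y$ of $g_0$ as generator. A character of order $\ell^i$ is said to have \emph{level} $i$. Since $\alpha$ is injective, so are the maps $\Lambda\to\Z_\ell[[y-1]]$ and $\F_\ell[G]\to\F_\ell[[y-1]]$. By the Weierstrass preparation theorem, there is a $j_0$ such that $h$ vanishes at no character of level $>j_0$. We multiply $h$ by $g_0^{\ell^{j_0}}-1$. Then $h\not\equiv0\bmod\ell$ still holds, and the good characters of $\Gamma_j$ are exactly those of level $>j_0$.

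For $j>j_0$, a \emph{standard lattice} is a $\Gamma_j$-stable lattice $J$ with $J_{\min}\subset J\subset J_{\max}$ in $H^\flat(X_j)$. Its group $\Aut(J)$ of Hodge isometries is finite and contains $\Gamma_j$. If an isometry $\Phi:J\to J'$ of standard lattices is equivariant for some identification of the covering groups, then $h\Phi$ is integral, because $hJ'\subset H(X'_j)$.

\begin{lem}\label{lem:levels}
Suppose that there is a Hodge isometry between $H(X_j)$ and $H(X'_j)$, or between standard lattices for $X_j$ and $X'_j$. Then there is one between the same lattices which preserves the decomposition into levels.
\end{lem}
\begin{proof}
Let $\Phi$ be the given isometry. By Sylow's theorem, after composing $\Phi$ with a Hodge isometry of its source, $\Gamma_j$ and $\Phi^{-1}\Gamma_j\Phi$ lie in a common finite $\ell$-group $\mathfrak S$.

A non-trivial irreducible rational representation $V$ of $\mathfrak S$ has dimension $(\ell-1)\ell^a$ for some $a$. Indeed, the degree and the Schur index of a complex constituent are powers of $\ell$, and its character field lies between $\Q(\zeta_\ell)$ and $\Q(\zeta_{\ell^\infty})$. Suppose that $V$ occurs in the source of $\Phi$, and let $n_i$ be the multiplicity of the $\Gamma_j$-module $\Q(\zeta_{\ell^i})$ in $V$. Then $n_i<\ell-1$ and
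\[
(\ell-1)\ell^a=n_0+(\ell-1)\sum_{i\geq1}n_i\ell^{i-1}.
\]
This forces $n_0=0$. By uniqueness of the expansion in base $\ell$, it also forces $n_i=0$ for $i\neq a+1$.

So the part of level $i$ is the sum of the irreducible $\mathfrak S$-submodules of dimension $[\Q(\zeta_{\ell^i}):\Q]$. The same description holds for the levels defined by $\Phi^{-1}\Gamma_j\Phi$.
\end{proof}

\begin{prop}\label{prop:sylow}
Let $X$ be primitive, and choose standard lattices $J_j\subset H^\flat(X_j)$. Then $\Gamma_j$ is a Sylow $\ell$-subgroup of $\Aut(J_j)$ for all large $j$.
\end{prop}
\begin{proof}
Suppose not. A proper subgroup of a finite $\ell$-group is properly contained in its normalizer. So for infinitely many $j$ there is a $\Psi_j\in\Aut(J_j)\setminus\Gamma_j$ which normalizes $\Gamma_j$ and satisfies $\Psi_j^\ell\in\Gamma_j$.

\medskip\noindent\emph{Step 1: $\Psi_j$ commutes with $\Gamma_j$ for large $j$.} Otherwise, for infinitely many $j$, it acts on $\Gamma_j$ by an automorphism of order $\ell$. A suitable power $\Psi'_j$ is then equivariant for the pair $\varphi_j=\alpha$, $\varphi'_j=(1+\ell^{j-1})\alpha$. We apply Proposition \ref{prop:limit}, with $X'=X$, to
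\[
\Phi_j=(1-y^{\ell^{j-1}})\,h\Psi'_j .
\]
Here $N=\{(g,g)\mid\alpha(g)\in\ell\Z_\ell\}$, and $\delta(x,x')=x^{-1}x'$. The torsion subgroup of $P$ is generated by $(g_0,g_0)$, which maps to $y^{-\ell^{j-1}}$. So the $b(\Phi_j)$, and hence their limit $b\neq0$, vanish on the identity component of $\widehat P$. Thus $b$ is non-zero on a component for which $\rho$ is non-trivial on the diagonal of $G\times G$.

Since $X$ has trivial stabilizer, the only $n$-dimensional fibre of $\delta$ is the diagonal $X$. Since $\pi_1(X)\to G$ is surjective, $H^{2n}_c(X,\LL_\rho)=0$. This contradicts Proposition \ref{prop:matrix}.

\medskip\noindent\emph{Step 2: for large $j$, $\Psi_j$ is a scalar on each $H_\chi(X)$.} Write $\sigma=\Sigma_{\mu\nu}$ and put $c_j=b(h\Psi_j)_{\mu\nu}\in\Z[\Gamma_j]$. The morphisms $\Phi_j=\sigma h\Psi_j-c_j$ are integral, and their norms are bounded by \eqref{eq:entries}. By construction $b(\Phi_j)_{\mu\nu}=0$.

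If $b(\Phi_j)\neq0$ for infinitely many $j$, we obtain a Hodge matrix $b\neq0$ for the diagonal $N$ with $b_{\mu\nu}=0$. It is linearly independent of the Hodge matrix $\Sigma$. But the bound in Proposition \ref{prop:matrix} equals $1$, because $X$ has trivial stabilizer. Hence $\sigma h\Psi_j=c_j$ on $H^\flat(X_j)$ for large $j$.

\medskip\noindent\emph{Step 3: $\Psi_j\in\Gamma_j$ for large $j$.} Let $j_0<i\leq j$. By Step 2, $\Psi_j$ acts on the part of level $i$ by an element of $\Q(\zeta_{\ell^i})$. This element is a root of unity of $\ell$-power order, so it is of the form $y^{e_i}$. Therefore $c_j\equiv\sigma h\,y^{e_i}$ modulo the $\ell^i$-th cyclotomic polynomial. Comparing the levels $i$ and $j$ modulo $\ell$, we find that
\[
(y-1)^{(\ell-1)\ell^{i-1}}\quad\text{divides}\quad\sigma h\cdot(y^{e_j-e_i}-1)\quad\text{in }\F_\ell[[y-1]].
\]
The series $\sigma h$ vanishes to some finite order $\lambda$, which does not depend on $j$. If $\ell^i$ does not divide $e_j-e_i$, then the last factor vanishes to order at most $\ell^{i-1}$, so $(\ell-2)\ell^{i-1}\leq\lambda$. Hence $\Psi_j=y^{e_j}$ on all levels above a bound which is independent of $j$.

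It follows that the integral matrix $b(h\Psi_j-hy^{e_j})$ is non-zero at only a bounded number of the $\ell^j$ characters, and its values are bounded. By Parseval's identity, the sum of the squares of its coefficients tends to $0$. So it vanishes for large $j$. Then $\Psi_j=y^{e_j}$ on $H^\flat(X_j)$, contrary to the choice of $\Psi_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
For $j>j_0$, let $R'_j\subset S\times S'$ be the set of pairs $(X,X')$ for which some standard lattices in $H^\flat(X_j)$ and $H^\flat(X'_j)$ are Hodge isometric. All such isometries lie in the lattice $\Hom(J_{\min},J'_{\max})$, so $R'_j$ is closed by Lemma \ref{lem:closed}. By Lemma \ref{lem:levels} they can be chosen to preserve the levels, and then they descend. Since $f_*$ maps standard lattices to standard lattices, the $R'_j$ decrease. Choose $k_0$ such that $R'_{k_0}=\bigcap_jR'_j$ for all pairs $S,S'$.

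Suppose that $H(X_k)\simeq H(X'_k)$ for some $k\geq k_0$. By Lemma \ref{lem:levels} we get a Hodge isometry $J_{\max}\simeq J'_{\max}$. So $(X,X')$ lies in $R'_k$, and hence in every $R'_j$. Let $\Phi_j:J_j\to J'_j$ be the corresponding isometries. By Proposition \ref{prop:sylow} and Sylow's theorem, we may assume that $\Phi_j^{-1}\Gamma_j\Phi_j=\Gamma_j$ for large $j$. Then $\Phi_j$ is equivariant for a pair $\varphi_j=\theta_j\alpha$, $\varphi'_j=\alpha$ with $\theta_j\in\Z_\ell^*$. Passing to a subsequence, we may assume that $\theta_j$ converges to some $\theta\in\Z_\ell^*$.

Proposition \ref{prop:limit}, applied to $h\Phi_j$, gives a non-zero Hodge matrix for a subgroup
\[
N\subset\{(g,g')\mid\theta\alpha(g)=\alpha(g')\}.
\]
By Proposition \ref{prop:matrix}, some translate of $T_N$ meets $X\times X'$ in dimension at least $n$. The first projection $T_N\to T$ has finite kernel, so $X$ lies in a translate of its image. As $\pi_1(X)\to G$ is surjective, this image is all of $T$. Therefore $N$ has rank $d$, and multiplication by $\theta$ preserves the $\Q$-span of $1,\tau,\dots,\tau^{d-1}$. Since $\tau$ is transcendental, $\theta$ is rational. Write $\theta=u/v$ in lowest terms, so that $T_N=\{(s^v,s^u)\mid s\in T\}$.

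Let $[m]$ denote the $m$-th power map of $T$. We have found $t,t'\in T$ such that $[v]^{-1}(tX)$ and $[u]^{-1}(t'X')$ have a common component. Both varieties are smooth and connected, so they are equal. In particular $[v]^{-1}(tX)$ is stable under $\ker[u]$. As $u$ and $v$ are coprime, $X$ is stable under $\ker[u]$ as well, which gives $u=\pm1$. In the same way $v=\pm1$. Thus $X'$ is a translate of $X$ or of $X^{-1}$.
\end{proof}

We now return to hypergeometric systems. Let $d\geq2$, and let $A=(\underline a_1,\dots,\underline a_s)$ be an integer matrix with $\Z A=\Z^d$ and homogenization $\widetilde A$. Let $U\subset\C^{s+1}$ be the set of those $\lambda$ for which
\[
f_\lambda=\lambda_0+\sum_{i=1}^s\lambda_ix^{\underline a_i}
\]
has Newton polytope $\operatorname{conv}(0,\underline a_1,\dots,\underline a_s)$ and is non-degenerate. The hypersurfaces $X_\lambda=\{f_\lambda=0\}$ are smooth, all their covers $X_{\lambda,\varphi}$ are connected, and their Euler characteristic is, up to sign, the normalized volume of the polytope \cite{DK}.

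A finite subgroup $B\subset(\Q/\Z)^d$ is the character group of a quotient $\varphi:G\to\Gamma$. Put
\[
\cM_B=\bigoplus_{\beta\in B}\cM^{\widetilde\beta}_{\widetilde A},
\]
where $\cM^{\widetilde\beta}_{\widetilde A}$ is the GKZ-system and $\widetilde\beta\in\Z\times\Q^d$ is a lift of $\beta$ which is not strongly resonant. By \cite[Theorem 2.1, Proposition 3.3]{Rei}, $\cM_B$ underlies a mixed Hodge module. It receives a morphism from the Gau\ss-Manin system of the family $X_{\lambda,\varphi}$, whose kernel and cokernel are constant with fibres $H^{d-1}(T)$ and $H^d(T)$. These have weights $>d-1$. So by Lemma \ref{lem:norm}, the part of weight $d-1$ of the variation defined by $\cM_B$ on $U$ has the fibres $H(X_{\lambda,\varphi})_\Q$. We equip it with the lattices $H(X_{\lambda,\varphi})$. Let $\mathcal P_B$ be its period map to the quotient of the period domain by the monodromy group.

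\begin{cor}\label{cor:GKZ}
Let $A$ be as above.
\begin{enumerate}
\item There is an integer $m\geq1$ such that, for every $B$ containing $(\frac1m\Z/\Z)^d$, the period map $\mathcal P_B$ is injective on $U/(\C^*\times T)$.
\item There is a cyclic group $B$ with the following property. For $\lambda,\lambda'\in U$ with non-zero coordinates, the polarized integral Hodge structures at $\lambda$ and $\lambda'$ are isomorphic if and only if $f_{\lambda'}(x)$ and $f_\lambda(tx^{\pm1})$ differ by a unit of $\cO(T)$, for some $t\in T$ and some sign.
\end{enumerate}
\end{cor}
\begin{proof}
Parallel transport commutes with the covering group, so $\mathcal P_B(\lambda)=\mathcal P_B(\lambda')$ gives an equivariant Hodge isometry. By Theorem \ref{thm:equiv}, $X_{\lambda'}$ is a translate of $X_\lambda$. The two Newton polytopes are equal, so $\lambda$ and $\lambda'$ lie in the same orbit. This proves the first claim. The stabilizer of $X_\lambda$ is trivial whenever the exponents occurring in $f_\lambda$ affinely generate $\Z^d$, so the second claim follows from Theorem \ref{thm:torelli}.
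\end{proof}

Every smooth projective variety can be embedded in some $\PP^d$ so that it is transversal to all coordinate subspaces. For such a $Y\subset\PP^d$, the preimage $Y_m$ under $(x_0:\dots:x_d)\mapsto(x_0^m:\dots:x_d^m)$ is smooth and carries an action of $(\Z/m)^d$.

\begin{cor}\label{cor:proj}
Let $0<n<d$, and fix a degree bound. There is an integer $m$ with the following property. Let $Y,Y'\subset\PP^d$ be smooth, connected, $n$-dimensional, transversal to all coordinate subspaces and of degree within the bound. If there is an equivariant Hodge isometry between the primitive integral cohomology lattices of $Y_m$ and $Y'_m$ in degree $n$, then a diagonal matrix maps $Y$ onto $Y'$.
\end{cor}
\begin{proof}
Put $X=Y\cap T$, and let $\mathcal N$ be the normal bundle of $Y$. The logarithmic tangent bundle of $Y$ is the kernel of a surjection $\cO_Y^d\to\mathcal N$. So the Euler characteristic of $X$ is, up to sign, the top Segre number of the ample bundle $\mathcal N$, which is non-zero.

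Let $\varphi$ be reduction modulo $m$. The hyperplane class is supported on the boundary, so $H(X_\varphi)$ is a sublattice of the primitive lattice of $Y_m$. A good character is non-trivial on the inertia group of every boundary divisor, so it does not occur in the cohomology of the boundary. Hence $h\cdot H^n(Y_m,\Q)=H^\flat(X_\varphi)$. The given isometry therefore restricts to an equivariant Hodge isometry $\Phi$ of the spaces $H^\flat$ for which $h\Phi$ is integral. This is all that was used in the proof of Theorem \ref{thm:equiv}.
\end{proof}

\begin{rem}
The integers $m$ and $k_0$ are obtained from descending chains of Hodge loci, and this is why they are not effective. The proofs also use both the lattice and the polarization, so they do not apply to isomorphisms of rational Hodge structures.
\end{rem}

\end{document}
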